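# On automorphy lifting and potential automorphy for GL_n over CM fields without self-duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an automorphy lifting theorem for $n$-dimensional $p$-adic Galois representations of CM fields which are de Rham and Hodge–Tate regular. No self-duality is assumed. There is no restriction on the $p$-adic completions of the field, the weights, the inertial types or the monodromy. We require $p>2n$ and the usual conditions on the residual image. As an application, all regular geometric representations satisfying these conditions are potentially automorphic.

## 1 Introduction

### 1.1 Background

Fix a prime $p$ and an isomorphism $\iota:\overline{\mathbb Q}_p\cong\mathbb C$. Let $F$ be CM or totally real. A regular algebraic cuspidal representation $\Pi$ of $\mathrm{GL}_n(\mathbb A_F)$ has a Galois representation $r_\iota(\Pi)$ [HLTT, Sch]. One expects every regular geometric lift of an irreducible $\overline{r_\iota(\Pi)}$ to be automorphic as well.

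For essentially conjugate self-dual representations, [BLGGT] treats potentially diagonalizable lifts. Bartlett, Le Hung and Levin verified that condition for potentially crystalline representations of weights $(2,1,0)$ when $p\ge5$ [BLL]. Matsumoto [M2] allowed arbitrary regular de Rham lifts when $n=2$, every $F_v$ above $p$ is $\mathbb Q_p$ or $\mathbb Q_{p^2}$, and the Serre weights are generic. Jiang [J1, J2] obtained results for $n=2$ when $F$ is totally real, $p$ is inert and the residual representation is generic at $p$.

Without self-duality, the known cases include:

- Fontaine–Laffaille and ordinary lifts [ACC+, MT];
- potentially Barsotti–Tate lifts for $n=2$ [CN];
- crystalline lifts of weight zero on a prescribed component [BCGNT];
- further crystalline cases which do not use Ihara avoidance [M1].

We remove the self-duality and the local conditions at the same time.

### 1.2 Main results

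Recall that $\bar\rho$ is *decomposed generic* if there is a prime $l\ne p$, totally split in $F$, such that at every $v\mid l$ the representation $\bar\rho$ is unramified and no two of its Frobenius eigenvalues have ratio $l$.

**Theorem 1.1** (Automorphy lifting theorem). *Let $F$ be CM or totally real, let $n\ge2$ and $p>2n$, and let $\rho:G_F\to\mathrm{GL}_n(\overline{\mathbb Q}_p)$ be continuous. Suppose that:*

1. *$\rho$ ramifies at only finitely many places.*
2. *At every $v\mid p$, $\rho$ is de Rham with distinct labelled Hodge–Tate weights.*
3. *$\bar\rho|_{G_{F(\zeta_p)}}$ is irreducible with adequate image.*
4. *$\bar\rho$ is decomposed generic, and $\bar\rho(\sigma)$ is scalar for some $\sigma\in G_F\setminus G_{F(\zeta_p)}$.*
5. *$\bar\rho\cong\overline{r_\iota(\Pi_0)}$ for a regular algebraic cuspidal representation $\Pi_0$ of $\mathrm{GL}_n(\mathbb A_F)$.*

*Then $\rho\cong r_\iota(\Pi)$ for a regular algebraic cuspidal representation $\Pi$ of $\mathrm{GL}_n(\mathbb A_F)$.*

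**Remark.** (1) The weight and level of $\Pi_0$ are arbitrary. Adequacy follows from irreducibility when $p\ge 2n+2$ [GHTT].

(2) Compared with [M2, Theorem 1.1], we drop the self-duality, the Serre weight condition, and the restrictions on $F_v$ and $n$. We add adequacy and condition 4, as in [ACC+, MT]. So for some small residual images our theorem does not contain that of [M2].

**Theorem 1.2** (Potential automorphy theorem). *Under the hypotheses of Theorem 1.1 other than 5, $\rho|_{G_{F'}}$ is automorphic for some finite CM extension $F'/F$. In particular, almost all Frobenius elements have algebraic eigenvalues, and there is an integer $w$ with $\mathrm{HT}_{\tau c}(\rho)=w-\mathrm{HT}_\tau(\rho)$ for all $\tau$.*

### 1.3 Strategy of proof

Patching as in [CG] gives a complex. Its Euler characteristic assigns a multiplicity to each component of the local lifting ring, and we must move the non-vanishing of this multiplicity from $\Pi_0$ to $\rho$. The derived Ihara avoidance of [ACC+] compares multiplicities modulo $p$. In general weight many components share a generic point modulo $p$, and their multiplicities might cancel. We get around this in three steps.

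First, we adjoin the normalized Hecke operators at $p$ and invert them modulo $p$. They need not be units in the lifting ring. This isolates one non-ordinary crystalline component in each weight, and Hida's independence of weight applies to it.

Second, we show that after base change this component contains any given crystalline representation whose Newton and Hodge polygons meet only at their ends. We join Breuil–Kisin modules by paths which ignore the monodromy condition. Here we use torus degeneration and convolution, following ideas of [K2, BLL]. Colmez's theorem that $\overline{\mathbb Q}_p$ is dense in $B_{\rm dR}^+$ then turns these paths into crystalline families over a larger field.

Third, a patched eigenvariety links semistable components to crystalline ones. This combines the construction of [BHS] with Urban's alternating multiplicities [U].

Finally, a tensor product with a dihedral representation, in the manner of Harris [Har], separates the two polygons.

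### 1.4 Organization of this paper

Sections 2 and 3 are local. Section 4 constructs the patched complexes and Section 5 compares their multiplicities. Section 6 proves the main theorems.

### 1.5 Notations

The coefficient field $E/\mathbb Q_p$ has integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$. We enlarge it finitely many times without comment, so that the embeddings and points we use are rational and the components we use are geometrically irreducible. Products of spectra of complete rings are completed. The cyclotomic character $\varepsilon$ has Hodge–Tate weight $-1$.

Let $K/\mathbb Q_p$ be finite, with uniformizer $\pi$ and residue field $k$ of order $q=p^f$. A *Hodge type* is a family of integers $\mu=(\mu_{\tau,1}<\dots<\mu_{\tau,n})$ indexed by $\tau:K\to E$. We put $m_{\tau,i}=\mu_{\tau,1}+\dots+\mu_{\tau,i}$.

We write $R_K^\square$, $R_K^{{\rm ss},\mu}$ and $R_K^{{\rm cris},\mu}$ for the universal, semistable and crystalline lifting rings. The residual representation is trivial unless another is specified. By [K3]:

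- the last two rings are reduced, flat, and equidimensional of relative dimension $n^2+[K:\mathbb Q_p]n(n-1)/2$;
- $R_K^{{\rm cris},\mu}[1/p]$ is regular;
- $R_K^{{\rm ss},\mu}[1/p]$ carries a universal filtered $(\varphi,N)$-module, and at each closed point it is formally smooth over the deformations of that module.

For semistable $r$, let $\Phi$ be $\varphi^f$ acting on one of the $f$ factors of $D_{\rm st}(r)$. Put
$$a_i(r)=\mathrm{tr}(\wedge^i\Phi)\prod_\tau\tau(\pi)^{-m_{\tau,i}}.$$
This is integral, and it is a unit exactly when the Newton and Hodge polygons meet at $i$. We call $r$ *contact-free* if $a_1,\dots,a_{n-1}$ are non-units. This property is stable under base change. It is constant on components, because $a_i$ is integral over $R_K^{{\rm ss},\mu}$.

## 2 Components of crystalline lifting rings

For crystalline $r,r'$ of type $\mu$, write $r\approx r'$ if their restrictions to some finite extension $L$ lie on one irreducible component of $\operatorname{Spec}R_L^{{\rm cris},\mu}$. This then holds over all larger fields. By regularity, $\approx$ is an equivalence relation.

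**Theorem 2.1.** *Any two contact-free crystalline representations of type $\mu$ are equivalent under $\approx$.*

After a twist we assume $\mu_{\tau,i}\ge0$.

### 2.1 Approximation of period matrices

Let $A$ be the affinoid algebra of the closed unit disc, with coordinate $z$, from which finitely many open discs avoiding $0$ and $1$ have been removed.

**Lemma 2.2.** *If $r:G_K\to\mathrm{GL}_n(A)$ is continuous and all its specializations are crystalline of type $\mu$, then $r_0\approx r_1$. In particular, isomorphic representations are equivalent.*

*Proof.* Some open subgroup $G_L$ maps into $1+\varpi M_n(A^\circ)$. The resulting map $R_L^\square\to A$ factors through $R_L^{{\rm cris},\mu}$, and $A$ is a domain. For the last assertion, conjugate by $(1-z)+z\gamma$ with $\gamma\in\mathrm{GL}_n(E)$. ∎

Put $B_A=B_{\rm cris}^+\widehat\otimes_{\mathbb Q_p}A$ and $\mathbf B_A=\varprojlim_m(B_{\rm dR}^+/t^m)\widehat\otimes_{\mathbb Q_p}A$. The fundamental exact sequence [Fo] gives an exact sequence of Banach modules
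$$0\to At^h\to B_A^{\varphi=p^h}\to\mathbf B_A/t^h\to0.\tag{2.1}$$

Let $t^\mu$ be the matrix whose $\tau$-component is $\mathrm{diag}(t^{\mu_{\tau,i}})$. For $b\in\mathrm{GL}_n(K_0\otimes E)$ and $g\in\mathrm{GL}_n(L\otimes E)$, let $D(b,g)$ be the following filtered $\varphi$-module over $L$. It has a basis $\mathbf d$ with $\varphi(\mathbf d)=\mathbf db$, and $\mathbf dg^{-1}$ is a basis adapted to the filtration, with degrees $\mu$.

**Lemma 2.3.** *Let $h\ge\max\mu_{\tau,i}$, $b\in\mathrm{GL}_n(K_0\otimes A)$ and $P\in M_n(B_A)$. Suppose that*
$$\varphi(P)=Pb,\qquad Q:=t^hP^{-1}\in M_n(B_A),\qquad P=\alpha t^\mu g\ \text{ with }\alpha,g\in\mathrm{GL}_n(\mathbf B_A).$$
*Then $g$ has a neighbourhood in $M_n(\mathbf B_A/t^{h+1})$ with the following property. For every finite $L/K$ and every $g'\in\mathrm{GL}_n(L\otimes A)$ in it, there is a continuous $r:G_L\to\mathrm{GL}_n(A)$ whose specializations $r_x$ are crystalline with $D_{\rm cris}(r_x)\cong D(b_x,g'_x)$.*

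*Proof.* Consider the Banach modules of row vectors
$$\mathcal U=\{x\in B_A^n:\varphi(x)=p^hxb,\ x\in t^h\mathbf B_A^n\},\qquad \mathcal Q=t^h\mathbf B_A^n/t^h\mathbf B_A^nt^\mu,$$
and the map $\theta_g:\mathcal U\to\mathcal Q$, $x\mapsto xg^{-1}$.

If $\theta_g(x)=0$, then $xQ$ is divisible by $t^{2h}$ and $\varphi(xQ)=p^{2h}xQ$. By (2.1), the rows of $t^hP$ are therefore an $A$-basis of $\ker\theta_g$.

Given $y\in t^h\mathbf B_A^n$, use (2.1) to find a row $w$ over $B_A^{\varphi=p^h}$ with $w\equiv yt^{-\mu}\alpha^{-1}\bmod t^h$. Then $wP\in\mathcal U$ maps to $y$. So $\theta_g$ is surjective. Since $\mathcal Q$ is the base change to $A$ of an $E$-Banach space, $\theta_g$ has a continuous $A$-linear section $s$.

For $g'$ near $g$, the operator $\theta_{g'}s$ is near the identity. Hence $\ker\theta_{g'}$ is free, with basis obtained by applying $1-s(\theta_{g'}s)^{-1}\theta_{g'}$ to the rows of $t^hP$. Let $P'$ be the matrix with these rows. It is close to $t^hP$. Thus $P'=\alpha't^{\mu+h}g'$, where $\alpha'\in M_n(\mathbf B_A)$ is close to $\alpha$ modulo $t$ and so is invertible.

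If $g'$ is defined over $L\otimes A$, then $\ker\theta_{g'}$ is stable under $G_L$. The formula $\sigma(P')=r(\sigma)^{-1}P'$ defines a continuous representation $r$. At every point $x$, the columns of $P'$ belong to $D_{\rm cris}(r_x)$ and form a basis of $r_x\otimes B_{\rm dR}$. The identities $\varphi(P')=p^hP'b$ and $P'g'^{-1}=\alpha't^{\mu+h}$ show that $r\otimes\varepsilon^h$ is as required. ∎

### 2.2 Families of Breuil–Kisin modules

Write $\mathfrak S=W(k)[[u]]\otimes\mathcal O=\prod_{\kappa\in\mathbb Z/f}\mathcal O[[u]]$, where $\varphi$ maps the factor $\kappa$ to the factor $\kappa+1$. Let $e_\tau$ be $u-\tau(\pi)$ in the factor below $\tau$ and $1$ in the others. Then $\mathcal E=\prod e_\tau$ is the Eisenstein polynomial of $\pi$. Let $\mathfrak S\langle z\rangle$ be the $p$-adic completion of $\mathfrak S[z]$.

A matrix $X$ over either ring has *type $\le\mu$* if its $i\times i$ minors are divisible by $\prod e_\tau^{m_{\tau,i}}$, with unit quotient for $i=n$. A matrix over $\mathfrak S$ has *type $\mu$* if, in addition, every exponent $m_{\tau,i}$ is attained.

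For $X$ of type $\le\mu$, put $b=X|_{u=0}$. There is a unique power series $\xi\equiv1\bmod u$ with
$$X\varphi(\xi)=\xi b.$$
The recursion $\xi_m=\sum_{j\le m/p}X_{m-pj}\varphi(\xi_j)b^{-1}$ shows that the norms of its coefficients grow at most polynomially. So $\xi$ converges on $|u|<1$. Its determinant $\prod_{j\ge0}\varphi^j(\det X/\det b)$ divides a power of $\lambda=\prod_{j\ge0}\varphi^j(\mathcal E/\mathcal E(0))$. In particular $\varphi(\xi)$ is invertible at $u=\pi$, so $\xi$ and $X$ have the same elementary divisors there.

Say that $X\in M_n(\mathfrak S)$ *represents* $r$ if $\xi=\beta(u-\pi)^\mu g$, where $\beta$ is invertible over $(K\otimes E)[[u-\pi]]$, the matrix $g\in\mathrm{GL}_n(K\otimes E)$ is constant, and $D(b,g)\cong D_{\rm cris}(r)$.

By [K1, §§1.2, 1.3, 2.1], any Frobenius matrix $X$ of the covariant Breuil–Kisin module of $r$ has type $\mu$ and represents $r$. If $\bar r$ is trivial, so is its étale $\varphi$-module. Hence
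$$\bar X=\bar Y^{-1}\varphi(\bar Y)\tag{2.2}$$
for some $\bar Y$ invertible over $k((u))\otimes\mathbb F$. Substituting $u^a$ for $u$ gives a matrix which represents the restriction of $r$ to $K(\pi^{1/a})$.

A *path* is a matrix $X(z)$ over $\mathfrak S\langle z\rangle$ of type $\le\mu$, of type $\mu$ at $z=0$ and $z=1$, which satisfies (2.2) with $\bar Y$ invertible over $(k((u))\otimes\mathbb F)[z]$.

**Proposition 2.4.** *If matrices representing $r$ and $r'$ are joined by a chain of paths, then $r\approx r'$.*

*Proof.* We first attach a period matrix to one path. Send $u$ to $[\pi^\flat]$, and let $\mathbf A\subset\mathbf W$ be the $p$-adically completed tensor products of $A_{\inf}\subset W(\mathbb C_p^\flat)$ with $\mathcal O\langle z\rangle$. The map $\varphi-1$ is surjective on $\mathbf W/\varpi$. By successive approximation, $\bar Y$ lifts to $Y\in\mathrm{GL}_n(\mathbf W)$ with $\varphi(Y)=YX$.

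The entries of $Y$ lie in $\mathbf A$. Indeed, suppose $Y=Y_0+\varpi^jZ$ with $Y_0$ over $\mathbf A$. Then $\varphi(Z)-ZX$ has entries in $\mathbf A$. The Gauss norm on $\mathbb C_p^\flat\otimes\mathbb F[z]$ gives $|\bar Z|^p\le\max(1,|\bar Z|)$. So $\bar Z$ is integral, and we conclude by induction on $j$.

In the same way there is $\mathfrak t\in A_{\inf}$, nonzero modulo $p$, with $\varphi(\mathfrak t)=p\mathcal E\mathfrak t/\mathcal E(0)$. The same estimate shows that $\mathfrak t^hY^{-1}$ has entries in $\mathbf A$ for large $h$. By (2.1), $\lambda\mathfrak t\in\mathbb Q_p^\times t$. As $\lambda$ is a uniformizer of $B_{\rm dR}^+$, the element $\mathfrak t$ is a unit there. Consequently $Y\in\mathrm{GL}_n(\mathbf B_A)$, and $P=Y\xi\in M_n(B_A)$ satisfies $\varphi(P)=Pb$ and $t^hP^{-1}\in M_n(B_A)$ for large $h$.

Now fix a decomposition $\xi=\beta(u-\pi)^\mu g$ over $(K\otimes E)[[u-\pi]]$ at each vertex of the chain. At the two ends use the given constant $g$. Along a path, Gaussian elimination gives such a decomposition over $(K\otimes A)[[u-\pi]]$ for a suitable $A$. It only requires inverting finitely many functions which are nonzero at $0$ and $1$.

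We can make $g(0)$ and $g(1)$ equal to the chosen matrices. They differ from these by units $s_0,s_1$ of the algebra $M_n\cap(u-\pi)^{-\mu}M_n(u-\pi)^\mu$. Multiply $g$ on the left by $(1-z)s_0+zs_1$ and shrink the affinoid.

Truncate each $g$ to a polynomial of degree at most $h$ in $u-\pi$. By Colmez [Co], $\overline K$ is dense in the Banach algebra $B_{\rm dR}^+/t^{h+1}$. Choose one $u'\in\overline K$ so close to $[\pi^\flat]$ that Lemma 2.3 applies to $g'=g(u')$ on every path. We obtain crystalline families over $L=K(u')$. Their filtered modules agree at the vertices, and at the ends they are those of $r|_{G_L}$ and $r'|_{G_L}$. Lemma 2.2 finishes the proof. ∎

### 2.3 Construction of paths

Fix an ordering of the pairs $(\tau_j,l_j)$, $1\le j\le M$, with $1\le l_j\le\mu_{\tau_j,n}$. A *word* consists of matrices $\bar g_0,\dots,\bar g_M\in\mathrm{GL}_n(\mathfrak S/\varpi)$ and *rows* $\omega_j\in\{0,1\}^n$, where $\omega_j$ has $\#\{i:\mu_{\tau_j,i}\ge l_j\}$ ones. Its *lifts* are the products
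$$X=g_0\,e_{\tau_1}^{\omega_1}\,g_1\cdots e_{\tau_M}^{\omega_M}\,g_M$$
with $g_j$ lifting $\bar g_j$. We only consider words satisfying (2.2). A word is *diagonal* if all $\bar g_j=1$.

Every lift has type $\le\mu$, because $\wedge^ie_\tau^\omega$ is divisible by $e_\tau^{\max(0,|\omega|-n+i)}$. Some lift has type $\mu$. To see this, note that the leading coefficient of $\wedge^iX$ at $e_\tau$ is a product of nonzero matrices separated by the $\wedge^ig_j$. Since $\wedge^i$ is irreducible, this product is nonzero after multiplying the $g_j$ by general constant matrices, and $1+\varpi M_n(\mathcal O)$ is Zariski dense.

Suppose that two words are joined by a family $\bar g_j(z)$, polynomial in $z$, for which (2.2) holds with $\bar Y$ as in the definition of a path. Lift the $\bar g_j(z)$ with prescribed values at $0$ and $1$. This joins any lifts of type $\mu$ of the two words by a path. So it suffices to connect words.

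We may always replace $K$ by $K(\pi^{1/a})$. This repeats each row $a$ times and preserves connections. We call it *scaling*.

**Lemma 2.5.** *If $\bar r$ is trivial, then $r$ is represented by a lift of a word which is connected to a diagonal word. If $r$ is also contact-free, there is no nonempty proper subset $J\subset\{1,\dots,n\}$ in which every row has the least possible number of ones.*

*Proof.* By the Iwasawa decomposition, choose the basis so that $\bar Y$ is upper triangular with powers of $u$ on the diagonal.

The maximal torsion-free quotient of $\mathfrak S^n/(X,e_\tau)$ has rank $\#\{i:\mu_{\tau,i}\ge1\}$ over $\mathcal O$. By the Bruhat decomposition, the kernel of the map from $\mathfrak S^n$ to this quotient is $ge_\tau^\omega\mathfrak S^n$ with $\bar g$ upper unitriangular. Thus $X=ge_\tau^\omega X'$, where the positive elementary divisors at $\tau$ have dropped by one. Repeating this exhibits $X$ as a lift of a word with all $\bar g_j$ upper unitriangular.

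Conjugate the $\bar g_j$ and $\bar Y$ by $\mathrm{diag}(z^n,\dots,z)$. This gives a polynomial family whose value at $z=0$ is diagonal.

By triangularity, $\pm a_i(r)$ is congruent to the number of subsets $J$ of size $i$ with the stated property. There is at most one such subset, since by regularity some row has exactly $n-i$ ones. This proves the last assertion. ∎

For a diagonal word, let $\sigma_\kappa$ be the sum of the rows lying over $\kappa$. Then $\bar Y=(u^{\nu_\kappa})_\kappa$, with $\sigma_\kappa=p\nu_{\kappa-1}-\nu_\kappa$. Let $\mathcal P_\kappa$ be the convex hull of the permutations of $\sum_{\tau\mid\kappa}\mu_\tau$.

We use two theorems of Gale and Ryser [Ry]. First, the possible row totals $\sigma_\kappa$, ignoring (2.2), are exactly the integer points of $\mathcal P_\kappa$. Second, two zero-one matrices with the same row and column sums are related by successive interchanges of submatrices $\left(\begin{smallmatrix}1&0\\0&1\end{smallmatrix}\right)\leftrightarrow\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

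Fix two columns $i,i'$. Give a row the sign $+$ if it reads $(1,0)$ there, and the sign $-$ if it reads $(0,1)$. Choose $\gamma(z)\in\mathrm{SL}_2(\mathbb F[z])$ acting on these two coordinates, with $\gamma(0)=1$ and $\gamma(1)$ a Weyl element. Conjugating a consecutive block of the word by $\gamma(z)$, in one factor $\kappa$, reverses the signs in that block at $z=1$. This gives two moves.

**Move A.** Take a block containing one $+$, one $-$ and no other signed rows. Its product modulo $\varpi$ commutes with $\gamma(z)$, so $\bar X$ is constant in the family. We can therefore permute the signs over $\kappa$ arbitrarily. By the interchange theorem, diagonal words with the same $(\sigma_\kappa)$ are connected.

**Move B.** Suppose that there is a $+$ over $\kappa$ and there are $p$ signs $-$ over $\kappa+1$. By Move A, make them the first signed row over $\kappa$ and the last $p$ signed rows over $\kappa+1$. Conjugate the corresponding initial and final blocks by $\gamma(z)$. This replaces $\bar X$ by $\Theta^{-1}\bar X\varphi(\Theta)$, where
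$$\Theta=\begin{pmatrix}1&0\\0&u^{-1}\end{pmatrix}\gamma(z)\begin{pmatrix}1&0\\0&u\end{pmatrix}\gamma(z)^{-1}$$
in the factor $\kappa$ and $\Theta=1$ elsewhere. So (2.2) persists. The move reverses these $p+1$ signs and adds a root to $\nu_\kappa$. The same holds with $+$ and $-$ exchanged.

*Proof of Theorem 2.1.* Extend $K$ so that both reductions are trivial, and take the diagonal words of Lemma 2.5.

We first connect each of them to a word with every $\sigma_\kappa$ in the relative interior of $\mathcal P_\kappa$. The sum of the rows belonging to $\tau$ is a rational convex combination of permutations of $\mu_\tau$. After scaling and Move A, we may therefore assume that the rows of each $\tau$ sum to a permutation of $\mu_\tau$. Each $\tau$ then orders the $n$ columns.

Join two columns by an edge if two embeddings order them differently. The connected components of this graph are intervals for any one of the orders, and the lowest component is an initial segment for all of them. By the last assertion of Lemma 2.5, which depends only on the $\sigma_\kappa$, the graph is connected.

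Fix an edge. Every $\kappa$ carries a signed row, and both signs occur somewhere. So some $\kappa$ and $\kappa+1$ carry opposite signs. Scale so that every row has many copies, and apply Move B. Both signs now occur over $\kappa$ and over $\kappa+1$, and no old row has disappeared. Continue around $\mathbb Z/f$, and do this for every edge. Now, for every nonempty proper $J$ and every $\kappa$, some row over $\kappa$ has a one in $J$ and a zero outside $J$. Hence $\sigma_\kappa$ is interior.

Let $\nu$ and $\nu'$ belong to the two words so obtained. Each $\nu_\kappa-\nu'_\kappa$ has coordinate sum zero. After scaling by $a$, we can pass from $a\nu$ to $a\nu'$ by adding roots, staying within a distance of the segment which is bounded independently of $a$. The corresponding $\sigma_\kappa$ have distance at least a constant times $a$ from the boundary of $a\mathcal P_\kappa$.

Over each $\kappa$, reserve $(p+1)\,n!$ embeddings and assign every permutation to $p+1$ of them. For large $a$, the Gale–Ryser theorem fills in the other rows so as to give any of these $\sigma_\kappa$. Move B is available for every root in such a word. So Moves A and B connect the two words, and Proposition 2.4 applies. ∎

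## 3 Refined semistable lifting rings

A *refined point* is a semistable lift $r$ of type $\mu$ with an ordering $\phi=(\phi_1,\dots,\phi_n)$ of the eigenvalues of $\Phi$. Put
$$\alpha_i=\phi_i\,q^{1-i}\prod_\tau\tau(\pi)^{i-1-\mu_{\tau,i}},\qquad U_i=\alpha_1\cdots\alpha_i,\qquad U_0=1.\tag{3.1}$$
The $U_i$ are integral by weak admissibility. Let $\mathcal R_K^\mu\subset\operatorname{Spec}R_K^\square[U_1,\dots,U_n]$ be the reduced closure of the refined points. It is flat over $\mathcal O$, finite over $\operatorname{Spec}R_K^{{\rm ss},\mu}$, and equidimensional of the same dimension.

### 3.1 The boundary of the ordinary locus

Assume $\zeta_p\in K$. Call $\mu$ *balanced* if each character $\prod_\tau\tau^{\mu_{\tau,i}}$ of $\mathcal O_K^\times$ has trivial reduction. Every type is balanced over all sufficiently large extensions. Put
$$\Delta=\prod_iU_i\cdot\prod_{i<j}(U_iU_{j-1}-U_jU_{i-1}).$$
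Inverting $\Delta$ makes the $\alpha_i$ and their differences invertible.

**Proposition 3.1.** *For balanced $\mu$, the closed subscheme $(\mathcal R_K^\mu)_{\mathbb F}[1/\Delta]$ of $\operatorname{Spec}(R_K^\square/\varpi)[U_1,\dots,U_n,1/\Delta]$ is regular and independent of $\mu$.*

*Proof.* Allow an arbitrary residual representation $\bar r$, and first consider a closed point $(\bar r,\bar U)$ with $\Delta(\bar U)\ne0$. At a refined point reducing to it, all $U_i$ are units. By weak admissibility, $r$ has a full invariant flag whose $i$-th character is crystalline of weights $(\mu_{\tau,i})_\tau$ and reduces to the unramified character $\mathrm{ur}(\bar\alpha_i)$.

Conversely, suppose that $\bar r$ has a flag with these characters, which are distinct. Let $\mathfrak b\supset\mathfrak n$ be the corresponding Borel and nilpotent subalgebras of $\mathrm{ad}\,\bar r$. Then $H^0(K,\mathrm{ad}\,\bar r/\mathfrak b)=H^2(K,\mathfrak n)=0$. So the lifts with a flag as above form a formally smooth quotient of the lifting ring. Its points are ordinary, hence semistable of type $\mu$, and the $U_i$ are functions on it.

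It follows that $(\bar r,\bar U)$ lies on $\mathcal R^\mu$ exactly when $\bar r$ has such a flag, and that $\mathcal R^\mu$ is then formally smooth at this point. The condition does not involve $\mu$.

To treat non-closed points we use the stacks $\mathcal X^{{\rm ss},\mu}$ of [EG, §4.8]. They are flat $p$-adic formal algebraic stacks of finite type, with versal rings the semistable lifting rings. Given balanced $\mu$ and $\mu'$, choose a smooth chart $\operatorname{Spf}B$ of $\mathcal X^{{\rm ss},\mu}\cup\mathcal X^{{\rm ss},\mu'}$ around the trivial representation. Let $B^\mu$ be the quotient corresponding to $\mu$.

The characteristic polynomial of $\Phi$ is defined over $B^\mu[1/p]$. Indeed, after a twist, it is computed from $\mathfrak M/u$ on the stack of Breuil–Kisin–Fargues modules used in *loc. cit.* That stack is proper over $\mathcal X^{{\rm ss},\mu}$, and over each versal ring the map becomes an isomorphism after inverting $p$.

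We can therefore define $\mathcal B^\mu\subset\operatorname{Spec}B[U_1,\dots,U_n]$ just as we defined $\mathcal R^\mu$. By excellence, this construction commutes with completion. The scheme $\mathcal B^\mu_{\mathbb F}[1/\Delta]$ is of finite type over $\mathbb F$. By the first part it is smooth, and it has the same closed points as $\mathcal B^{\mu'}_{\mathbb F}[1/\Delta]$. So the two are equal. Completion of $B/\varpi$ is a regular morphism, and versal rings agree up to formally smooth variables. This gives the proposition. ∎

Assume from now on that $p>n$. Let $c$ be the permutation matrix of the cycle $(1\,2\cdots n)$. Consider the Fontaine–Laffaille module over $\mathcal O[[x]]$ with weights $0,\dots,n-1$ and Frobenius matrix
$$\big(c+\mathrm{diag}(x,x^2,\dots,x^n)\big)\,\mathrm{diag}(1,p,\dots,p^{n-1}).$$
It gives a crystalline family of representations of $G_{\mathbb Q_p}$. Call $K$ *large* if $\zeta_p\in K$ and this family is residually trivial on $G_K$. Its Hodge type is then balanced.

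Over the completion of $\mathcal O[[x]]$ at $(\varpi)$, order the Frobenius eigenvalues by slope, and reduce modulo $\varpi$. Computing leading principal minors, we obtain a map
$$\eta_K:R_K^\square[U_1,\dots,U_n]\to\mathbb F[[x]]$$
with $\alpha_i\mapsto x^{fi}$ for $i<n$ and with $U_n$ mapping to a unit. In particular $\eta_K(\Delta)\ne0$.

By Proposition 3.1, $\ker\eta_K$ is a regular point of $\mathcal R_K^\mu$ for every balanced $\mu$. Let $\mathcal N_K^\mu$ be the unique irreducible component through it.

**Corollary 3.2.** *The characteristic zero points of $\mathcal N_K^\mu$ are crystalline and contact-free. Restriction to a finite extension $L$ maps $\mathcal N_K^\mu$ into $\mathcal N_L^\mu$.*

*Proof.* A relation $\phi_j=q\phi_i$ on the component would make $\alpha_j/\alpha_i$ constant, which is false at $\eta_K$. So $N=0$.

At $\eta_K$, the function $a_i$ equals $U_i$ up to a constant unit. For $i<n$ this is a non-unit of $\mathbb F[[x]]$. So $a_i$ is not a unit in the normalization of the component.

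Finally, since $\mu$ is balanced, restriction sends $\eta_K$ to $\eta_L$. ∎

### 3.2 Semistable points on the trianguline variety

Let $\mathcal T$ be the character space of $(K^\times)^n$ and $\mathcal W$ that of $(\mathcal O_K^\times)^n$. The trianguline variety $X_K\subset(\operatorname{Spf}R_K^\square)^{\rm rig}\times\mathcal T$ is the closure of the pairs $(r,\delta)$ where $r$ has a triangulation with regular parameter $\delta$. These pairs form a dense open subset, and $X_K$ is equidimensional of dimension $n^2+[K:\mathbb Q_p]n(n+1)/2$ [BHS, Théorème 2.6].

We give a refined point the parameter $\delta_i=\mathrm{ur}(\phi_i)\prod_\tau\tau^{-\mu_{\tau,i}}$. Call the point *good* if:

- **(a)** $\phi_1\cdots\phi_i/\prod_{j\in J}\phi_j$ is not a root of unity for any $i$ and any $J\ne\{1,\dots,i\}$ of size $i$;
- **(b)** whenever $\phi_j/q\phi_i$ is a root of unity, $i<j$ and $N$ maps the $j$-th eigenline onto the $i$-th;
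- **(c)** the flag of eigenlines is in general position with respect to every Hodge filtration.

Goodness is stable under base change. A good point is a regular point of $\mathcal R_K^\mu$, since its eigenvalues are distinct and its Weil–Deligne representation is generic.

We will use the following observation twice.

$(*)$ *If the gaps $\mu_{\tau,i+1}-\mu_{\tau,i}$ are large compared with the valuations of the $U_j$, then the point is good and crystalline.*

Indeed, the slopes of the $\phi_i$ are then increasing and far apart, and weak admissibility forces (c).

**Lemma 3.3.** *Let $z=(r,\delta)$ be good.*

1. *$z$ is a smooth point of $X_K$, and $X_K\to\mathcal W$ is flat at $z$.*
2. *If $\delta'\ne\delta$ is obtained by permuting the $\mu_{\tau,i}$ and keeping $\phi$, then $(r,\delta')\notin X_K$.*

*Proof.* By (b) and (c), the $(\varphi,\Gamma)$-module $D$ of $r$ has a triangulation $D_\bullet$ with parameter $\delta$. By (a), each $H^0((D/D_{i-1})(\delta_i^{-1}))$ is a line.

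The cohomology of a family of $(\varphi,\Gamma)$-modules is a perfect complex in degrees $[0,2]$, compatible with base change [KPX, §4.4]. Near $z$, represent the cohomology of the universal $D(\delta_1^{-1})$ by a complex which is minimal at $z$. On the zero locus of its first differential there is a universal map from the rank one module of $\delta_1$ to $D$. This map is saturated near $z$, since saturation can be checked on one compact fundamental annulus.

Pass to the quotient and repeat. We obtain a closed subspace $X'$ of a neighbourhood of $z$ which represents triangulations with the universal parameter. Near $z$ it contains $X_K$.

Let $\mathfrak b\subset\mathrm{End}(D)$ be the stabilizer of $D_\bullet$. By duality, $H^2(\mathfrak b)^\vee$ embeds in $D_{\rm st}(\mathfrak b^\vee(1))^{\varphi=1,N=0}$. This space is zero, because by (b) $\mathrm{ad}\,N$ maps the diagonal matrices onto the $q^{-1}$-eigenspace of $\mathrm{Ad}\,\Phi$. So $X'$ is smooth at $z$, and the Euler characteristic formula gives $\dim X'=\dim X_K$.

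The points of $X'$ with the same weight as $z$ are semistable of type $\mu$ [HS, §2]. So this fibre has codimension $\dim\mathcal W$, and $X'\to\mathcal W$ is flat at $z$. Hence regular parameters are dense in $X'$ near $z$, and $X'=X_K$ there. This proves 1.

By semicontinuity, at every point of $X_K$ there is a nonzero map from the module of $\delta'_1\cdots\delta'_i$ to $\wedge^iD$. In the situation of 2, for some $i$ and $\tau$ this gives an eigenvector of $\wedge^i\Phi$ with eigenvalue $\phi_1\cdots\phi_i$ lying in $\mathrm{Fil}_\tau^{m_{\tau,i}+1}$. That contradicts (a) and (c). ∎

Say that a component $\mathcal Z$ of $\mathcal R_K^\mu$ is *accessible* if $K$ is large and there are a balanced type $\mu'$ and good points $z\in\mathcal Z$ and $z'=(r',\phi')\in\mathcal R_K^{\mu'}$ such that:

- $z$ and $z'$ lie on the same irreducible component of $X_K$;
- $r'$ lies in the image of $\mathcal N_K^{\mu'}$.

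**Proposition 3.4.** *Let $(r,\phi)$ be a contact-free refined point with non-decreasing slopes. For every sufficiently large finite extension $L/K$, all components of $\mathcal R_L^\mu$ through its restriction are accessible.*

*Proof.* After extending $K$, we may assume that $q$ and the $\phi_i$ generate a torsion-free group. Then raising $\Phi$, $\phi$ and $q$ to a common power induces an isomorphism on formal deformations of $(\Phi,N,\phi)$. Indeed, the power map is étale at $\Phi$, and $q\,\mathrm{Ad}\,\Phi$ has no nontrivial root of unity as an eigenvalue.

By formal smoothness, the branches at our point over $K$ and over any $L$ correspond. So every component over $L$ through the point contains the image of one of the finitely many components $\mathcal Z$ over $K$ through it. It suffices to treat one such $\mathcal Z$.

For fixed $N$, the possible $\Phi$ form a torsor under the centralizer of $N$, which is connected. So at the generic point of $\mathcal Z$, the eigenvalues of $\Phi$ form strings $c,qc,q^2c,\dots$, one for each Jordan block of $N$, with algebraically independent initial terms. The Hodge filtrations are in general position there. By our assumption on slopes, $\phi$ lists each string in increasing order. Thus (a)–(c) hold outside countably many proper closed subsets. By Baire's theorem, $\mathcal Z$ has a good point $z$, which is again contact-free.

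Take a small connected smooth neighbourhood $\Omega$ of $z$ in $X_K$ on which the $|U_i|$ are constant. By Lemma 3.3, its image in $\mathcal W$ is open. So $\Omega$ contains a point $z'=(r',\phi')$ of algebraic weight $\mu'$ with very large gaps. By $(*)$, this point is good and crystalline. It is contact-free, since its slopes increase and $|U_i|<1$ for $i<n$.

Restriction maps $\Omega$ into $X_L$, because points with non-integral differences of weights are dense in $\Omega$. So $z$ and $z'$ remain on a common component over every $L$. Extend $K$ so that it is large and $\mu'$ is balanced. By Theorem 2.1 and Corollary 3.2, $r'|_{G_L}$ lies in the image of $\mathcal N_L^{\mu'}$ for all sufficiently large $L$. ∎

## 4 Patched complexes

### 4.1 The global setting

Let $p>n$, let $F$ be imaginary CM, and let $\bar\rho$ satisfy conditions 3–5 of Theorem 1.1. Let $\mathfrak m$ be its maximal ideal in the Hecke algebra. As in [ACC+, §6.5], fix a finite set of places $S=S_p\sqcup R\sqcup S_a$, with $S_p$ the places above $p$, and assume the following.

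- Every prime which ramifies in $F$ or lies below $S$ splits in an imaginary quadratic subfield of $F$.
- For each $p$-adic place $\bar v$ of $F^+$ there is another, $\bar v'$, such that the remaining $p$-adic places have total degree greater than $\frac12[F^+:\mathbb Q]$.
- $\bar\rho$ is everywhere unramified and is trivial at $S_p\cup R$. For $v\in S_p$ the field $F_v$ is large. We have $R=R^c$, and $q_v\equiv1\bmod p$ for $v\in R$.
- $S_a$ consists of two places of different residue characteristics at which $H^2(F_v,\mathrm{ad}\,\bar\rho)=0$.

The level away from $p$ is Iwahori at $R$, pro-$v$ Iwahori at $S_a$, and maximal elsewhere. Let $\mathcal K_p=\prod_{v\mid p}\mathrm{GL}_n(\mathcal O_{F_v})$, with Iwahori subgroup $I$.

Put $T_R=\prod_{v\in R}(k_v^\times)^n$ and $\Gamma=\mathcal K_p\times T_R$. The letter $\chi$ denotes either the trivial character of $T_R$ or a fixed character $\chi_0$, with $\chi_0^p=1$, whose $n$ components at each $v$ are distinct.

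For Hodge types $\mu=(\mu_v)_{v\mid p}$, let $V_\mu$ be the usual lattice in the corresponding algebraic representation. Let $U_{v,i}$ be the double coset operator of $\mathrm{diag}(\pi_v1_i,1_{n-i})$ at level $I$. We rescale the action of this matrix so that it is trivial on the lowest weight of $V_\mu$. This normalization corresponds to (3.1). Put $\mathcal R^\mu=\prod_v\mathcal R_{F_v}^{\mu_v}$ and $l_0=n[F^+:\mathbb Q]-1$.

We use the following known results. In (I)–(III), assertions about Galois representations hold modulo nilpotent ideals whose exponents are bounded in terms of $n$ and $[F:\mathbb Q]$.

**(I)** The Hecke algebras localized at $\mathfrak m$ carry lifts of $\bar\rho$. With coefficients twisted by $\chi$, inertia at $v\in R$ has the characteristic polynomial prescribed by $\chi_v$ [ACC+, Theorems 2.3.7 and 3.1.1].

**(II)** Take level $\mathcal K_p$ and coefficients in a lattice in $V_\mu\otimes\sigma$, where $\sigma$ is an irreducible constituent of $\mathrm{Ind}_I^{\mathcal K_p}E$. Then the lift factors through $R_{F_v}^{{\rm ss},\mu_v}$ at each $v\mid p$. Moreover, let $h$ be an integral element of the Bernstein centre whose associated symmetric function of the eigenvalues of $\Phi$ lies in this ring. Then $h$ acts through that function. This is Hevesi's torsion local–global compatibility theorem [He], which extends [CN, Theorem 4.2.15].

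**(III)** There is a system of Taylor–Wiles levels $Q_N$, $N\ge1$, with diamond groups $\Delta_N$ ([ACC+, §§6.2, 6.5], and [MT] for adequate image). It comes with a power series ring $S_\infty$ over $\mathcal O$ in the diamond and framing variables, and a ring $R_\infty=(\widehat\otimes_{v\in S}R_v^\square)[[y_1,\dots,y_g]]$. For any level and coefficients at $p$:

- the derived $\Delta_N$-invariants of the localized complex at level $Q_N$ give the original complex;
- the Galois representation at level $Q_N$ is classified by a deformation ring $R_N$, compatibly with the diamond operators;
- the framed version of $R_N$ is a quotient of $R_\infty$.

Let $R^\chi$ be the quotient of $(\widehat\otimes_{v\in R\cup S_a}R_v^\square)[[y_1,\dots,y_g]]$ given by the conditions in (I). Then $\mathcal R^\mu\times\operatorname{Spec}R^\chi$ is equidimensional of dimension
$$d+1:=\dim S_\infty-l_0.$$

**(IV)** We have $R^1/\varpi=R^{\chi_0}/\varpi$, and the generic points of both $R^1$ and $R^{\chi_0}$ have characteristic zero. The scheme $\operatorname{Spec}R^{\chi_0}$ is irreducible. Each generic point of $\operatorname{Spec}R^1/\varpi$ lies on a unique component of $\operatorname{Spec}R^1$ ([T, §3], [ACC+, §6.2]).

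**(V)** The localized cohomology with coefficients $V_\mu[1/p]$ is cuspidal, and it is concentrated in $l_0+1$ consecutive degrees [ACC+, Theorem 2.4.10].

### 4.2 Patching in all weights

Let $\mathfrak a\subset S_\infty$ be the augmentation ideal. We write $U$ for the family $(U_{v,i})$.

**Proposition 4.1.** *There are a surjection $\Lambda=S_\infty[[x_1,\dots,x_s]]\to R_\infty$ and a bounded complex $\mathcal C$ of finite projective $S_\infty[[\Gamma]]$-modules with the following properties. For $J\subset\mathcal K_p$ open, put*
$$C(J,W,\chi)=\mathcal C\,\widehat\otimes_{\mathcal O[[J\times T_R]]}(W\otimes\chi).$$

1. *$\Lambda$ acts up to homotopy. So do the double coset operators at $p$ for any monoid acting on $W$. These actions commute and are functorial in $W$.*
2. *$C(J,W,1)/\mathfrak a$ computes the localized cohomology at level $J$. Up to nilpotents, $\Lambda$ acts on it through the global deformation ring.*
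3. *The support of $H^*(C(I,V_\mu,\chi))[1/p]$ over $\Lambda[U]$ lies in $\mathcal R^\mu\times\operatorname{Spec}R^\chi$.*
4. *If $W$ has finite length, the support of $H^*(C(J,W,\chi))$ has dimension at most $d$.*

*Proof.* We patch completed complexes as in [GN]. At level $Q_N$, a finite triangulation of the Borel–Serre compactification gives a perfect complex of $\mathcal O[\Delta_N][[\Gamma]]$-modules. It computes cohomology with any coefficients by tensor product. Localize it, choose a minimal representative, and adjoin the framing variables. By (III), the sizes of its terms are independent of $N$.

Hecke operators away from $S$ are represented by chain endomorphisms. An element $g\in\mathrm{GL}_n(F\otimes\mathbb Q_p)$ gives a chain map which is semilinear for conjugation by $g$ on a fixed open subgroup of $\Gamma$. The operator $[JgJ]$ is the composite of a transfer, this chain map tensored with the action of $g$ on $W$, and a projection.

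Let $\Gamma_N$ be a cofinal sequence of open normal subgroups of $\Gamma$. Let $\mathbb T_N$ be the framed Hecke algebra at level $Q_N$ with coefficients $(\mathcal O/\varpi^N)[\Gamma/\Gamma_N]$. Lift the map from $S_\infty$ to the framed deformation ring to a map $S_\infty\to R_\infty$, and extend it to $\Lambda$ by sending the $x_j$ to fixed generators. By (I) and (III), we get an $S_\infty$-algebra map from $\Lambda$ to $\mathbb T_N$ modulo a nilpotent ideal. Lift it to $\mathbb T_N$, and represent the $x_j$ by chain maps.

All these maps, and the homotopies expressing their relations, are matrices of bounded size over compact rings. Take their limits along a non-principal ultrafilter. This gives 1 and 2.

The complexes have bounded length. So nilpotence on cohomology with bounded exponent implies nilpotence up to homotopy with bounded exponent. The relations in (I) and (II) therefore pass to the limit. After inverting $p$, $\mathrm{Ind}_I^{\mathcal K_p}1$ is a direct sum of the representations $\sigma$, and the symmetric functions of the operators $\phi_i$ defined by (3.1) are central. This gives 3.

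For $J=\mathcal K_p$ and $W=V_\mu/\varpi$, assertion 4 follows from the integral statements (I) and (II). By induction on highest weights, it follows for every irreducible mod $p$ representation of $\mathcal K_p$. The general case follows by dévissage and induction from $J$. ∎

## 5 Multiplicities of components

Let $\mathcal Z$ be a component of $\mathcal R^\mu$ and $\mathcal D$ a component of $\operatorname{Spec}R^\chi$. Let $\mathfrak z$ be the generic point of $\mathcal Z\times\mathcal D$, and put
$$m(\mathcal Z,\mathcal D)=\sum_i(-1)^i\,\mathrm{length}_{\Lambda[U]_{\mathfrak z}}H^i(C(I,V_\mu,\chi))_{\mathfrak z}.$$
From now on $\mathcal D$ is a component of $\operatorname{Spec}R^1$ unless stated otherwise.

### 5.1 Global points

**Lemma 5.1.**

1. *Let $\Pi$ contribute to the localized cohomology at level $I$ with coefficients $V_\mu$. Refine $r_\iota(\Pi)$ by non-decreasing slopes at all $v\mid p$. Then $m(\mathcal Z,\mathcal D)\ne0$ for some $\mathcal Z\times\mathcal D$ through this point.*
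2. *If $m(\mathcal Z,\mathcal D)\ne0$, then every lift of $\bar\rho$ which is unramified outside $S$ and has a refinement on $\mathcal Z\times\mathcal D$ is automorphic.*
3. *If $\mathcal Z$ and $\mathcal Z'$ lie over the same product of crystalline components, then $m(\mathcal Z,\mathcal D)=m(\mathcal Z',\mathcal D)$.*

*Proof.* Localize $C=C(I,V_\mu,1)$ at $\mathfrak a$. By (V), its minimal representative has length at most $l_0$. By Proposition 4.1, its cohomology has codimension at least $l_0$. So it has cohomology in only one degree, and that module is Cohen–Macaulay of codimension $l_0$ [CG, Lemma 6.2].

Each $\Pi_v$ is generic, so it is induced from twists of Steinberg representations. The orderings occurring in its Iwahori invariants are the shuffles of the corresponding strings $c,qc,\dots$. Hence the given refined point lies in the support. Any component of the support through it proves 1.

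In 2, the point lies in the support of $H^*(C)$ and above $\mathfrak a$. By Nakayama's lemma it lies in the support of $H^*(C/\mathfrak a)[1/p]$. Now use (V).

In 3, localize at the generic point of the unrefined component. There the $\phi_i$ are distinct and no two have ratio $q$. So every geometric composition factor of the cohomology, as a module for the Iwahori–Hecke algebra, is the same irreducible principal series. Each ordering occurs in it exactly once. ∎

### 5.2 Change of weight and level

For balanced $\mu$, put $\mathcal N^\mu=\prod_v\mathcal N_{F_v}^{\mu_v}$.

**Proposition 5.2.** *Whether $m(\mathcal N^\mu,\mathcal D)$ vanishes is independent of the balanced type $\mu$ and of $\mathcal D$.*

*Proof.* For balanced $\mu$, projection to the lowest weight gives a map $V_\mu/\varpi\to\mathbb F$ which is equivariant for $I$ and for the rescaled matrices defining the $U_{v,i}$. The product of these matrices kills its kernel. Also $\chi\equiv1\bmod\varpi$. So, after inverting $\prod U_{v,i}$,
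$$H^*(C(I,V_\mu/\varpi,\chi))\cong H^*(C(I,\mathbb F,1)).\tag{5.1}$$

For each $v\mid p$, take the closure of the component through $\eta_{F_v}$ of the regular scheme in Proposition 3.1. Form the product of these with a component of $\mathcal D_{\mathbb F}$, and let $\eta$ be a generic point of the product. It has dimension $d$ and does not depend on $\mu$.

By Proposition 3.1 and (I)–(IV), exactly one component of $\mathcal R^\mu\times\operatorname{Spec}R^\chi$ passes through $\eta$. It is $\mathcal N^\mu\times\mathcal D$ for $\chi=1$, and $\mathcal N^\mu\times\operatorname{Spec}R^{\chi_0}$ for $\chi=\chi_0$. Write $\mathcal N^\mu\times\mathcal D_\chi$ for it.

Let $H$ be a cohomology group of $C(I,V_\mu,\chi)$ localized at $\eta$. By Proposition 4.1(4), $H/\varpi$ has finite length. The function $\mathrm{length}(H/\varpi)-\mathrm{length}(H[\varpi])$ is additive and vanishes on modules of finite length. By Proposition 4.1(3), it equals the generic length of $H$ along $\mathcal N^\mu\times\mathcal D_\chi$ times a positive integer $e(\mu,\chi)$. Taking alternating sums and using (5.1) gives
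$$e(\mu,\chi)\,m(\mathcal N^\mu,\mathcal D_\chi)=\sum_i(-1)^i\,\mathrm{length}\,H^i(C(I,\mathbb F,1))_\eta.$$
The right side is independent of $\mu$ and $\chi$. Varying $\mu$ proves independence of the weight. Comparing each $\mathcal D$ with $\mathcal D_{\chi_0}$ proves independence of $\mathcal D$. ∎

### 5.3 Finite slope families

**Proposition 5.3.** *Let $z\in\mathcal Z\subset\mathcal R^\mu$ and $z'\in\mathcal Z'\subset\mathcal R^{\mu'}$ be good at every $v\mid p$. Suppose that $z_v$ and $z'_v$ lie on the same irreducible component of $X_{F_v}$ for every $v$. Then $m(\mathcal Z,\mathcal D)\ne0$ if and only if $m(\mathcal Z',\mathcal D)\ne0$.*

*Proof.* We take $\chi=1$ throughout.

*Step 1: a smaller base.* By Proposition 4.1(4), choose elements $s_1,\dots,s_d$, part of a system of parameters of $S_\infty/\varpi$, which cut down to a point the supports for all irreducible $W$. Put $S'=\mathcal O[[s_1,\dots,s_d]]$.

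Over $S'[[\mathcal K_p]]$, the $T_R$-coinvariants of $\mathcal C$ form a bounded complex of projective pseudocompact modules. Modulo the radical its cohomology is finite-dimensional. So it is homotopy equivalent to a bounded complex of finite projective modules. We transport all operators to that complex. Let $\mathfrak B=(\operatorname{Spf}S')^{\rm rig}$.

*Step 2: the eigenvariety.* Now let $\mathcal W$ and $\mathcal T$ denote the products over $v\mid p$. Tensor the complex over $I$ with the distribution modules attached to affinoids of $\mathcal W$, and extend scalars to affinoids of $\mathfrak B$. The operator $\prod U_{v,i}$ is compact on each term, because the corresponding matrix acts compactly on the distribution modules.

The eigenvariety construction [Han, §§3–4] therefore applies, with base $\mathfrak B\times\mathcal W$. It gives a closed analytic subspace
$$\mathcal V\subset(\operatorname{Spf}\Lambda)^{\rm rig}\times\mathcal T,$$
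finite over a Fredholm hypersurface, which is the support of the finite slope cohomology sheaves $\mathcal H^i$. Here weights and $U$-eigenvalues are identified with parameters $\delta$ by interpolating (3.1).

Put $\mathfrak X=\prod_vX_{F_v}\times(\operatorname{Spf}R^1)^{\rm rig}$. It is equidimensional of dimension $d+\dim\mathcal W$.

We claim that every irreducible component of $\mathcal V$ of this dimension is a component of $\mathfrak X$. Such a component surjects onto a component of the Fredholm hypersurface. So its points of algebraic weight, with gaps large compared with the slope, are Zariski dense. By the control theorem, these points occur in the cohomology with algebraic coefficients. By Proposition 4.1(3), $(*)$ and Lemma 3.3(1), they lie on $\mathfrak X$. This proves the claim.

For a component $\mathcal Y$ of $\mathfrak X$, let $m(\mathcal Y)$ be the alternating sum of the generic lengths of the $\mathcal H^i$ along it.

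*Step 3: multiplicities at points.* Let $x$ be a point lying over $(a,\kappa)\in\mathfrak B\times\mathcal W$. Let $e(x)$ be the alternating sum of the dimensions of its generalized eigenspaces in the cohomology of the derived fibre at $(a,\kappa)$.

After completion at $(a,\kappa)$, a bounded slope part of the complex is perfect and splits according to the points $x$. So $e(x)$ is also the alternating sum of the ranks of the completed stalks $\widehat{\mathcal H}^i_x$ over the base. Components of smaller dimension contribute rank zero. By Step 2:

- $e(x)=0$ if $x\notin\mathfrak X$;
- $e(x)$ is a positive multiple of $m(\mathcal Y)$ if $x$ lies on just one component $\mathcal Y$ of $\mathfrak X$.

For $x$ of algebraic weight $\mu$, define $e^{\rm cl}(x)$ in the same way from $C(I,V_\mu,1)$ over $S'$. We use the locally analytic BGG resolution ([Jo], [U, §3.3]). It resolves the dual of the space of locally polynomial functions of weight $\mu$, which has the same finite slope cohomology as $V_\mu$. Its terms are the distribution modules for the permuted weights. Like the control theorem, it is a statement about coefficient modules, so it applies to our complex. It gives
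$$e^{\rm cl}(x)=\sum_w(-1)^{\ell(w)}e(w\cdot x),\tag{5.2}$$
where $w$ permutes the $\mu_{\tau,i}$ and keeps $\phi$.

*Step 4.* Choose a regular closed point $y$ of $\mathcal D[1/p]$ lying on no other component, and take $x=(z,y)$. By Lemma 3.3(2) and Step 3, only $w=1$ contributes to (5.2).

By Lemma 3.3(1), $x$ lies on a unique component $\mathcal Y$ of $\mathfrak X$. It also lies on a unique component of $\mathcal R^\mu\times\operatorname{Spec}R^1$. So $e^{\rm cl}(x)$ is a positive multiple of $m(\mathcal Z,\mathcal D)$. Thus $m(\mathcal Z,\mathcal D)\ne0$ if and only if $m(\mathcal Y)\ne0$. The point $(z',y)$ gives the same $\mathcal Y$. ∎

**Theorem 5.4.** *Let $\Pi$ be as in Lemma 5.1(1). Let $\rho$ be a lift of $\bar\rho$ which is unramified outside $S$, unipotently ramified at $R$, and semistable and regular at $p$. Refine $\rho$ and $r_\iota(\Pi)$ by non-decreasing slopes. If, at every $v\mid p$, all components through these two points are accessible, then $\rho$ is automorphic.*

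*Proof.* Lemma 5.1(1) gives $m(\mathcal Z,\mathcal D)\ne0$ for a component through $r_\iota(\Pi)$. By accessibility, Proposition 5.3 and Lemma 5.1(3), $m(\mathcal N^{\mu'},\mathcal D)\ne0$ for some balanced $\mu'$. By Proposition 5.2, this holds for all balanced $\mu'$ and all $\mathcal D$.

Applying Lemma 5.1(3) and Proposition 5.3 in the opposite direction, a component through $\rho$ has nonzero multiplicity. Conclude by Lemma 5.1(2). ∎

## 6 Applications to automorphy lifting and potential automorphy

We use solvable base change and descent for regular algebraic cuspidal representations whose Galois representations remain irreducible [ACC+, Proposition 6.5.13].

All solvable extensions below are chosen linearly disjoint from the field cut out by the residual representation and $\zeta_p$, and split above a decomposed generic prime. There are infinitely many such primes, so this is compatible with finitely many other local requirements. These choices preserve conditions 3 and 4.

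**Proposition 6.1.** *Let $F$ be imaginary CM and $p>n$, and assume conditions 1–5 of Theorem 1.1. Then $r_\iota(\Pi_0)$ is de Rham at all $v\mid p$. If it and $\rho$ become contact-free at all these places after a finite extension, then $\rho$ is automorphic.*

*Proof.* Let $R$ contain the places away from $p$ where $\rho$ or $\Pi_0$ ramifies, together with their conjugates. After a solvable CM extension, we may assume that:

- $\Pi_0$ has Iwahori-fixed vectors at every finite place;
- $\rho$ is semistable at $p$ and unipotently ramified at $R$;
- the local conditions of §4.1 hold.

Compose with a totally real cyclic field of degree five in which $p$ splits, and then with suitable imaginary quadratic fields. This gives the first two conditions of §4.1. The scalar element in condition 4 supplies $S_a$. These are the usual reductions of [ACC+, §6.5].

By (II), $r_\iota(\Pi_0)$ is now semistable at $p$, with the expected weights and Frobenius eigenvalues. Apply Proposition 3.4 to both representations at every $v\mid p$. Make a further solvable extension whose completions contain the fields it provides, and repeat the reductions above. Theorem 5.4 applies over the resulting field, and we descend. ∎

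*Proof of Theorem 1.1.* After a quadratic extension we may assume that $F$ is imaginary. Let $\widetilde F$ be the Galois closure over $\mathbb Q$ of the field cut out by $\bar\rho$ and $\zeta_p$. Let $\mathbb F$ contain the eigenvalues of $\bar\rho$, and fix a prime $m$ not dividing $2p\,\#\mathbb F^\times$.

Choose an imaginary quadratic field $M$ in which $p$ is inert and which is ramified at a prime unramified in $\widetilde F$. Choose an anticyclotomic character $\psi$ of $G_M$ of order $m$, and an algebraic character $\theta_0$ of $G_M$ with Hodge–Tate weights $(1,0)$. Put
$$\theta=\theta_0^k\psi,\qquad s=\mathrm{Ind}_{G_M}^{G_{\mathbb Q}}\theta.$$
Here $k$ is a multiple of the order of $\bar\theta_0$ with $k>4b$, where $[-b,b]$ contains all Hodge–Tate weights of $\rho$ and $r_\iota(\Pi_0)$.

The image of $\bar s$ is the dihedral group $D$ of order $2m$. Every nontrivial Galois subfield of the field it cuts out contains $M$. So that field is linearly disjoint from $\widetilde F$.

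We check Proposition 6.1 for $\rho\otimes s$, which has dimension $2n<p$.

*Adequacy.* The image of $G_{F(\zeta_p)}$ is $H\times D$, where $H$ is adequate and $D$ is irreducible of order prime to $p$. Its semisimple elements span the matrix algebra. The required groups $H^1$ vanish by the Künneth formula. So it is adequate.

*Condition 4.* Choose the scalar element to be trivial in $D$. Choose a decomposed generic prime $l$ for $\bar\rho$ whose Frobenius has order $m$ in $D$. The new ratios of eigenvalues lie outside $\mathbb F$, so they differ from $l$.

*Regularity and residual automorphy.* The weights of $s$ are $0$ and $k$, so both $\rho\otimes s$ and $r_\iota(\Pi_0)\otimes s$ are regular. Base change $\Pi_0$ to $FM$, twist by $\theta$, and apply automorphic induction [AC], with the usual normalizing twist. This gives a regular algebraic cuspidal representation with Galois representation $r_\iota(\Pi_0)\otimes s$.

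*No contact.* Since $p$ is inert in $M$, both slopes of $s$ are $k/2$. So the slopes of either tensor product lie in $[k/2-b,\,k/2+b]$. Its first $n$ Hodge–Tate weights are at most $b$, and its last $n$ are at least $k-b$. The difference of the Newton and Hodge polygons therefore increases strictly up to $n$ and then decreases strictly to zero at $2n$. It is positive at every interior vertex.

Hence $\rho\otimes s\cong r_\iota(\Pi')$ for some regular algebraic cuspidal $\Pi'$. By strong multiplicity one, $\Pi'$ is invariant under the quadratic character of $FM/F$. By [AC] it is induced from a cuspidal representation of $\mathrm{GL}_n(\mathbb A_{FM})$, which is regular algebraic after the normalizing twist. The Galois representation of the latter is one of the two irreducible summands $\rho\otimes\theta$ and $\rho\otimes\theta^c$ of $(\rho\otimes s)|_{G_{FM}}$. Untwisting and descending to $F$ proves the theorem. ∎

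*Proof of Theorem 1.2.* We may again assume that $F$ is imaginary. Qian constructs a finite CM extension $F'/F$ over which $\bar\rho$ is automorphic, linearly disjoint from any given finite extension, and preserving decomposed genericity. See [Q, Theorem 1.1] and the deduction of [Q, Theorem 1.4] from it. Conditions 1–5 then hold over $F'$, so Theorem 1.1 applies.

The last two assertions follow over $F'$ from Clozel's rationality theorem and purity lemma [Cl, Théorème 3.13, Lemme 4.9]. They then hold over $F$. ∎
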